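\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Twisted mixed subdivisions and local moves]{Twisted mixed subdivisions and\\ the failure of all local moves for triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that no system of local moves connects the triangulations of point sets in dimension three. There are sets of $n$ points in general position in $\R^3$ whose triangulations fall into two classes, such that passing from the first class to the second requires removing a linear number of pairwise disjoint tetrahedra in a single step. The second class contains all regular triangulations. The linear bound is best possible, and it answers a question of Shewchuk in the negative. A linear gap also occurs in every higher dimension. The proof applies the Cayley trick to a plane tropical curve and its dual subdivision turned by a right angle. The resulting mixed area vanishes, and this forces tetrahedra to appear.
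\end{abstract}

\maketitle

\section{Introduction}

\noindent
A regular subdivision of a point configuration is dual to a tropical hypersurface, and much of what is known about subdivisions rests on this duality. Building on work of Develin and Sturmfels \cite{DS}, Dochtermann, Joswig and Sanyal \cite{DJS} combined it with the Cayley trick to study regular mixed subdivisions of dilated simplices. They closed by asking how much survives without regularity; see \cite{Horn,Noren} for answers in their setting. Behind this lies a basic problem of the subject: how far from the regular triangulations can a triangulation be?

The usual way to make this precise is through bistellar flips. The regular triangulations are connected by flips \cite{GKZ}, and so are all triangulations of a planar point set \cite{Lawson,DRS}. Santos found disconnected flip graphs in dimensions six and five \cite{San00,San05}, and one in general position in dimension six \cite{San06}. Liu found one for a product of two simplices \cite{Liu}. The question for dimension three goes back to \cite{EPW,Joe} and is Problem~28 in \cite{MO}; see \cite{Khoury} for sets of eight points.

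A disconnected flip graph may only mean that flips are too small a repertoire. In 2003 Shewchuk asked whether there is \emph{any} local operator which, guided by some objective function, takes every triangulation of a point set in $\R^3$ to the Delaunay triangulation \cite{DO}. We know of no earlier result, in any fixed dimension, which rules out moves of arbitrary bounded size.

In this paper we show that there is no such operator. For every large $n$ we construct $n$ points in general position in $\R^3$ whose triangulations are divided into \emph{locked} and \emph{unlocked} ones. Both classes contain triangulations using all the points, and every regular triangulation is unlocked. If $T$ is locked and $T'$ is not, then $T$ has $\Omega(n)$ pairwise disjoint tetrahedra which are missing from $T'$ (Theorem~\ref{thm:main}). Thus one cannot leave the locked class even if each step may retriangulate, in any way, the union of the stars of $o(n)$ vertices. The failure of flips is the smallest special case. More generally, moves centered at $k$ points can leave $2^{\Omega(n/k)}$ equivalence classes, and a linear gap occurs in every dimension $d\ge3$.

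To exclude all moves at once we need a statement about all triangulations of the point set. It comes from the fact, also used for counting cells in \cite[\S6.1]{DJS}, that the total volume of the mixed cells does not depend on the mixed subdivision. Place a tropical curve in front of a tiny copy of its dual subdivision, turned by a right angle. Then dual edges are parallel, and the mixed area is zero. Any triangulation with the same boundary data has the same mixed area, so its mixed cells must be flat, and for generic data this determines them. In this way six edges force a large number of other edges. We let these be the boundary data of further copies, and we close the chain of implications up into a long cycle.

Several ingredients have precedents. Dual graphs with parallel edges are the reciprocal figures of Maxwell \cite{Maxwell}. Twisting a prism in order to restrict the apex over a triangle is the idea behind Sch\"onhardt's polyhedron \cite{Sch}, and it was turned into a forcing device in \cite{RS,BDR}. The closest earlier constructions in dimension three are the triangulations with very few flips of Santos \cite{SanFew}. Our Lemma~\ref{lem:extend} is a quantitative form of an extension theorem of Whitehead and Bing \cite{Whitehead,Bing}.

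Section~\ref{sec:webs} introduces webs and the mixed area identity. In Section~\ref{sec:network} we assemble webs into a network, and in Section~\ref{sec:clusters} we derive the point set and its locked triangulations. Section~\ref{sec:forcing} contains the forcing argument. The main theorem and its consequences follow in Section~\ref{sec:main}, and Section~\ref{sec:final} lists some problems that remain.

\section{Tropical curves and twisted mixed subdivisions}\label{sec:webs}

\noindent
This section fixes the terminology and describes the building block of the construction. For background on triangulations we refer to \cite{DRS}.

\subsection{Triangulations and moves}

A \emph{triangulation} of a finite set $A\subset\R^3$ is a geometric simplicial complex with vertices in $A$ which covers $\conv(A)$. It is \emph{full} if it uses all of $A$. We write $T\setminus T'$ for the set of tetrahedra of $T$ which are not in $T'$. The set $A$ is in \emph{general position} if no four of its points are coplanar.

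\begin{dfn}[$k$-move]
Two triangulations $T$ and $T'$ of $A$ differ by a \emph{$k$-move} if there is a set of at most $k$ points of $A$ which contains a vertex of every tetrahedron in $T\setminus T'$ and in $T'\setminus T$.
\end{dfn}

In general position a flip exchanges the two triangulations of five points, so it is a $2$-move. So is the removal of an edge of arbitrary degree by triangulating its link. Any move involving at most $k$ tetrahedra is a $k$-move.

We write $[a,b,c,d]$ for an oriented tetrahedron. It is \emph{positive} if $\det(b-a,c-a,d-a)>0$, and \emph{degenerate} if this determinant vanishes. The following criterion is standard.

\begin{lem}\label{lem:chain}
Let $\conv(A)=\Delta$ be a tetrahedron. Let $Z$ be a sum of positive or degenerate tetrahedra with vertices in $A$ such that $\partial Z=\partial\Delta$. Then the positive tetrahedra of $Z$ cover $\Delta$ and have disjoint interiors. If $A$ is in general position, they form a triangulation.
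\end{lem}

\begin{proof}
The number of tetrahedra containing a generic point is the winding number of $\partial Z$ about that point. This gives the first claim. In general position, if two tetrahedra do not meet in a common face, then they contain the two parts of a Radon partition of five points. So a vertex of one is interior to the other, or an edge of one crosses a triangle of the other. In both cases the interiors overlap.
\end{proof}

\subsection{Webs}

A \emph{frame} at $x\in\R^3$ is a positively oriented affine coordinate system with origin $x$. In a frame we write $p=(p',z(p))\in\R^2\times\R$, and we identify the \emph{base plane} $\Pi=\{z=0\}$ with $\R^2$. A point $p$ is \emph{in front} if $z(p)>0$. Its \emph{image} is then $\bar p=p'/z(p)$. Indices $i\in\{1,2,3\}$ are read cyclically.

\begin{dfn}[Web]
A \emph{web} at $x$ consists of a finite set $V$ of points in front with distinct images, a regular triangulation using all these images, and three \emph{tips} $u_1,u_2,u_3$ in front. We require that
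\begin{enumerate}
\item the triangulation has exactly three boundary vertices $\bar v_1,\bar v_2,\bar v_3$, in counterclockwise order, and
\item there is an interior point $o$ of this triangle such that each $\bar v_i$ lies strictly between $o$ and $\bar u_i$.
\end{enumerate}
The \emph{edges} of the web are the pairs $vw$ coming from the triangulation, called \emph{bounded}, and the three \emph{legs} $v_iu_i$. The \emph{axis} is the line through $x$ with image $o$.
\end{dfn}

Prolong the images of the legs to rays. The plane is then divided into \emph{regions}: the triangles, and three unbounded convex regions $R_1,R_2,R_3$, where $R_i$ borders $\bar v_i\bar v_{i+1}$. A \emph{potential} is a convex function $f$ whose domains of linearity are the regions. It is a tropical polynomial with real exponents, and the web is its tropical curve.

Let $J$ be the counterclockwise rotation by a right angle. Given $f$, put
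\[
c_R=J\,\nabla(f|_R)\in\Pi,\qquad c_i=c_{R_i},\qquad C_v=\conv\{c_R:\bar v\in R\}\quad\text{for } v\in V.
\]
We call $S=\{c_R\}$ the \emph{cluster}. If an edge is directed from $v$ to $w$, its \emph{dual edge} is directed from $c$ to $d$, where $c$ and $d$ belong to the regions on its left and on its right, respectively.

\begin{prop}\label{prop:web}
Fix a web and an index $i$.
\begin{enumerate}
\item A continuous function which is affine on each region is determined by its values on $\bar V$ and its normal slope on $R_i$, and these data can be chosen freely. The potentials form a nonempty open set of such functions.
\item For each potential the polygons $C_v$ subdivide the counterclockwise triangle $N=c_1c_2c_3$. The edges of this subdivision are the dual edges, and the leg $v_iu_i$ is dual to $c_ic_{i-1}$.
\item If $cd$ is dual to $vw$, then $d-c$ is a positive multiple of $\bar w-\bar v$, and $C_v$ lies to the right of $cd$.
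\end{enumerate}
\end{prop}

\begin{proof}
After subtracting an affine function we may assume that $f$ vanishes at $\bar v_1,\bar v_2,\bar v_3$. Let $\ell_j$ be the affine function which vanishes at $\bar v_j$ and $\bar v_{j+1}$ and equals $-1$ at $o$. Then $f=\lambda_j\ell_j$ on $R_j$. Since $\ell_{j-1}=\ell_j$ along the $j$-th ray, continuity means $\lambda_1=\lambda_2=\lambda_3$. If the values on $\bar V$ induce the triangulation and $\lambda_1$ is large, then $f$ is strictly convex across each edge. This proves~(1).

Part (2) is the usual duality between a tropical curve and the subdivision of its Newton polygon, rotated by $J$. For (3), the left gradient minus the right gradient is a positive multiple of $J(\bar w-\bar v)$, and $J^2=-1$. Moreover, the regions around $\bar v$ in counterclockwise order give the vertices of $C_v$ in counterclockwise order, so $dc$ is a counterclockwise edge of $C_v$.
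\end{proof}

\subsection{The mixed area identity}

For distinct $a,b\in\Pi$ and $p$ in front put
\[
\varphi_{ab}(p)=\frac{\det(b-a,\,p'-a)}{z(p)} .
\]
This is $|b-a|$ times the cotangent of the dihedral angle at the line $ab$ between $p$ and the left half of $\Pi$. We have $\varphi_{ba}=-\varphi_{ab}$, and for $p,q$ in front
\begin{equation}\label{eq:vol}
\det(b-a,p-a,q-a)=z(p)z(q)\bigl(\varphi_{ab}(p)-\varphi_{ab}(q)\bigr).
\end{equation}

Suppose a counterclockwise triangle $a_1a_2a_3\subset\Pi$ is subdivided into convex polygons $P$. Assign a point $p_P$ in front to each $P$, and assign a point $v_i$ in front to the outside of the side $a_{i-1}a_i$. The \emph{gap} of an edge $ab$ of the subdivision is $\varphi_{ab}(p)-\varphi_{ab}(q)$, where $p$ and $q$ are assigned to its left and its right. It does not depend on the direction of the edge.

\begin{lem}\label{lem:sum}
The sum of all gaps equals
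\[
\sum_P\frac{2\area(P)}{z(p_P)}\;-\;\sum_{i=1}^3\varphi_{a_{i-1}a_i}(v_i).
\]
\end{lem}

\begin{proof}
The sum of $\det(b-a,p'-a)$ over the counterclockwise edges $ab$ of $P$ is $2\area(P)$, for every $p'$. Now collect the terms by polygons.
\end{proof}

\begin{rem}
If all the assigned points have the same height, then by the Cayley trick \cite{HRS} a horizontal slice is part of a planar mixed subdivision. The gaps are proportional to the areas of its mixed cells, and the lemma says that their sum depends only on the boundary. For a tiny triangle this remains true up to a small error, whatever the heights are.
\end{rem}

\begin{example}
The mechanism is already visible for the tropical line with apex $0$ and with $\bar u_1=(1,0)$, $\bar u_2=(0,1)$, $\bar u_3=(-1,-1)$ on its rays. Its turned dual has the vertices $c_1=(0,0)$, $c_2=(0,-1)$, $c_3=(1,0)$. Shrink it by a factor $\eps$, and suppose that a triangulation contains this triangle and the three triangles $\{\eps c_{i-1},\eps c_i,u_i\}$. If the apex in front of the small triangle has the image $(\xi,\zeta)$, then the three gaps are $-\eps\zeta$, $\eps\xi$ and $\eps(\zeta-\xi)$, up to $O(\eps^2)$. They must be nonnegative, so $\xi$ and $\zeta$ vanish in the limit.
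\end{example}

\section{A network of webs}\label{sec:network}

\noindent
Fix integers $m\ge6$ and $r\ge1$. We construct a triangulation $T_0$ with $O(mr)$ vertices which contains $r$ cyclic chains of webs, each of length $m$. Constants in bounds on numbers of simplices are absolute.

\subsection{Sites and their webs}

Let $D$ be a regular dodecahedron. Orient each facet counterclockwise as seen from outside, and draw an \emph{arc} from each of its vertices to the vertex two steps ahead. Every vertex $y$ then has three out-neighbors and three in-neighbors.

Take an orthonormal frame at $y$ whose base plane is tangent to the circumsphere, with $D$ in front. By rotational symmetry the images of the out-neighbors and of the in-neighbors form two different equilateral triangles inscribed in one circle. Enlarge the first triangle slightly, and then turn it by a much smaller angle. This gives a triangle $\bar v_1\bar v_2\bar v_3$ with center $o=\bar v_0$ and the following properties.
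\begin{enumerate}
\item[(A)] Each triangle $\bar v_0\bar v_i\bar v_{i+1}$ has the image of one out-neighbor in its interior.
\item[(B)] The in-neighbors can be numbered $x_1,x_2,x_3$ so that $\bar x_i$ is interior to $R_i$.
\end{enumerate}
Choose $\bar u_i$ on the $i$-th ray so that $\bar u_i,\bar v_{i+1},\bar x_i$ are not collinear. Let $B_i\subset R_i$ be the convex hull of $\bar u_i$, $\bar v_{i+1}$ and a small disc about $\bar x_i$. It meets the boundary of $R_i$ only in its extreme points $\bar u_i$ and $\bar v_{i+1}$. In particular the three sets $B_i$ are disjoint.

We regard images as points on the sphere of directions at $y$, seen from outside. Let $s_0$ be the direction opposite to $v_0$. The half great circle from $v_0$ through $v_i$ and $u_i$ to $s_0$ crosses the base plane once. Let $s_i$ be a direction slightly to the left of this crossing. Then the three paths $v_iu_is_is_0$ meet only in $s_0$, and they meet $B_i$ only in $\bar u_i$ and $\bar v_{i+1}$. With $\delta_i=(\bar u_i-\bar v_i,0)$ we also have
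\begin{equation}\label{eq:back}
\det(\delta_i,s_i,u_i)>0\qquad\text{and}\qquad\det(\delta_i,s_0,s_i)>0 .
\end{equation}
Indeed, up to a rotation and positive factors, $\delta_i=(1,0,0)$, $u_i=(*,0,1)$, $s_0=(0,0,-1)$ and $s_i=(1,\theta,0)$ with $\theta>0$. Both determinants then equal $\theta$.

Next we unroll this graph. Fix a vertical direction and a small absolute constant $\alpha>0$. For $1\le\nu\le r$ and $0\le j<m$ take a copy of $D$ raised by $\alpha(\nu m+\min(j,m-j))$. Its twenty vertices are the \emph{sites} of \emph{layer} $j$ of \emph{ring} $\nu$. For every arc $p\to q$ of $D$, draw an arc from the copy of $p$ in layer $j$ to the copy of $q$ in layer $j+1$ (modulo $m$) of the same ring.

Perturb the sites slightly into general position, so that arcs meet only in common endpoints. Each site inherits a frame, the directions $v_i,u_i,s_i$ and the sets $B_i$ by translation. For small $\alpha$ all the properties above persist, and $\bar x_i$ stays inside its disc.

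Now let $\rho>0$ be very small. Around each site $y$ place eleven \emph{satellites}
\[
v_0(y),\dots,v_3(y),\quad u_1(y),u_2(y),u_3(y),\quad s_0(y),\dots,s_3(y)
\]
at distance $\rho$ in the corresponding directions. If $x$ is the $i$-th in-neighbor of $y$, then the \emph{port} of the arc $x\to y$ is the triple
\[
\{\,y,\ u_i(y),\ v_{i+1}(y)\,\}.
\]
It is not coplanar with $x$, by the choice of $\bar u_i$.

The web at $x$ has the tips $u_i(x)$. Its set $V$ consists of $v_0(x),\dots,v_3(x)$ and the ports of the three arcs leaving $x$. By (A), each triangle $\bar v_0\bar v_i\bar v_{i+1}$ has the image of one port in its interior. We take a regular triangulation which refines these three triangles and has the three ports as cells. To get one, start from heights inducing the three triangles, lower the nine port points by the same small amount, and perturb generically. The web has $33$ bounded edges and three legs. No edge of it joins two sites or two different ports.

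Let $G_x$ be the graph formed by the edges of this web and the six edges $u_is_i$ and $s_is_0$. It projects to an embedded graph on the sphere of directions at $x$. The faces of this spherical graph correspond to the regions of the web, and the face corresponding to $R_i$ contains $B_i$. Let $K_x$ be the cone over $G_x$ with apex $x$, and let $K$ be the union of all $K_x$.

\begin{prop}\label{prop:complex}
For small $\rho$, the union $K$ is a geometric simplicial complex.
\end{prop}

\begin{proof}
Each $K_x$ is a complex, because $G_x$ projects injectively. Each triangle of $K_x$ lies within distance $\rho$ of one arc leaving $x$, and we assign it to such an arc. Triangles assigned to disjoint arcs are disjoint.

Let $\sigma$ be assigned to $x\to y$, where $x$ is the $i$-th in-neighbor of $y$. Every vertex of $\sigma$ is in the port or within distance $\rho$ of $x$. Hence $\sigma$ lies in the pointed convex cone over $B_i$ with apex $y$. So it meets a triangle assigned to another arc entering $y$ at most in $y$, and then $y$ is a vertex of both.

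It remains to compare $\sigma$ with a triangle $\tau$ of $K_y$. They can meet only in the rays from $y$ through $u_i(y)$ and $v_{i+1}(y)$, which are extreme rays of the cone. Both $\sigma$ and $\tau$ meet each of these rays in the convex hull of their vertices on it. Thus $\sigma\cap\tau$ is a union of two common faces. Being convex, it is a common face.
\end{proof}

\subsection{Filling the complement}

The complex $K$ has height $O(mr)$, and every horizontal slab of thickness one meets $O(1)$ of its simplices. Let $\Delta$ be a tetrahedron containing $K$ in its interior.

\begin{lem}\label{lem:extend}
There is a triangulation $T_0$ of $\Delta$ with $O(mr)$ vertices which contains $K_0=K\cup\partial\Delta$ as a subcomplex and has no further edges between vertices of $K_0$.
\end{lem}

\begin{proof}
We first enlarge $K_0$ to a complex $L$ by treating its triangles, and then its edges, one at a time. Let $\sigma$ be the simplex to be treated. Projecting along $\sigma$, the current simplices containing $\sigma$ give a simplicial fan in a line or a plane. Complete this fan by putting a bounded positive number of new rays into each uncovered sector. For each new ray choose a point which projects onto it and is very close to the barycenter of $\sigma$. For each new cone add the join of $\sigma$ with the points representing its rays.

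The result is again a complex. Two simplices containing $\sigma$ meet properly because their cones do. Now consider a new simplex, let $\sigma'\supseteq\sigma$ be its face spanned by the earlier vertices, and let $\tau$ be an earlier simplex not containing $\sigma$. Some plane contains the common vertices of $\sigma'$ and $\tau$ and strictly separates their other vertices. The barycenter of $\sigma$ lies strictly on the side of $\sigma'$, and hence so do the new points. So the new simplex meets $\tau$ properly.

The triangles were treated first, so in the second stage the uncovered sectors are bounded by rays of new points. Hence no new edge joins two vertices of $K_0$. In the end every edge of $K_0$ is surrounded by tetrahedra. Therefore each simplex in the frontier $F$ of $|L|$ has at most one vertex in $K_0$. Every slab of thickness one still meets $O(1)$ simplices. Discard the simplices outside $\Delta$.

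Cut $\Delta$ by $O(mr)$ horizontal planes into closed slabs, each of which meets $O(1)$ tetrahedra of $L$. Cut each slab by the facet planes of these tetrahedra. On each horizontal cutting plane take the common refinement from both sides. This gives $O(mr)$ convex cells, and the closure of $\Delta\setminus|L|$ is a union of cells. Subdivide that closure barycentrically. This induces a subdivision of $F$. Extend it to $L$ by coning each simplex outside $F\cup K_0$ from an interior point, in order of increasing dimension. No simplex of $K_0$ is subdivided, and no new edge joins two of its vertices.
\end{proof}

By stellar subdivisions of tetrahedra we can raise the number of vertices of $T_0$ to any larger value.

\subsection{General position}

A small perturbation of the vertices keeps $T_0$ a triangulation. We may also perturb the base planes and the axes. The webs remain webs, and \eqref{eq:back} remains true, provided that each tip $u_i(x)$ stays in the plane spanned by $v_i(x)$ and the axis at $x$. Write $\Pi_x$ and $S_x$ for the base plane and the cluster at $x$. In the next statement points are regarded as vectors in the frame at $x$.

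\begin{prop}\label{prop:generic}
After such a perturbation, potentials can be chosen so that the following hold at every site $x$.
\begin{enumerate}
\item[(G1)] The vertices of $T_0$ are in general position, and $x$ is the only one on $\Pi_x$.
\item[(G2)] Let $c\ne d$ be in $S_x$, and let $p\ne q$ be vertices other than $x$. Then $d-c\in\lin(p,q)$ only if $\{p,q\}$ is an edge of the web at $x$ and $\{c,d\}$ is its dual edge. No three points of $S_x$ are collinear.
\item[(G3)] Let $cd$ be dual to a leg $vu$, with $d-c=t(\bar u-\bar v)$. Let
\[
k=(c+t\bar u,\,t)=(d+t\bar v,\,t).
\]
Suppose that $k\in\conv(C)+\cone(P)$, where $\emptyset\ne C\subseteq S_x$, the set $P$ consists of vertices other than $x$, and $|C|+|P|\le3$. Then $C\cup P$ contains $\{c,u\}$ or $\{d,v\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Each condition, once achieved, persists under smaller perturbations of the data. So we can treat them in turn.

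(G1) Choose the axes and all vertices except the tips generically. The plane allowed for $u_i(x)$ then contains only two of these vertices, namely $x$ and $v_i(x)$. Choose the tips one at a time, each off the planes allowed for the other tips and off the planes spanned by three earlier vertices. Then choose the base planes generically.

(G2) Suppose first that $cd$ is dual to $vw$, so that $d-c$ spans $\Pi_x\cap\lin(v,w)$. If $\{p,q\}\ne\{v,w\}$, then $\lin(p,q)\cap\lin(v,w)$ is a line by (G1). A generic $\Pi_x$ does not contain it.

Otherwise $c$ and $d$ belong to regions without a common edge. One of these is a triangle, and it has two vertices outside the other. By Proposition~\ref{prop:web}(1) we can vary $f$ at these two vertices while keeping it fixed on the other region. This moves $d-c$ in an open subset of $\Pi_x$, so a generic potential gives the first claim.

The first claim excludes three collinear points if two of their regions share an edge. If no two do, then at most one of the regions is unbounded, and one of the triangles has a vertex outside the other two regions. Varying $f$ at this vertex moves the point of that triangle parallel to the opposite edge and fixes the other two points. By the first claim this direction is not parallel to the line through those two points. So a generic potential gives the second claim.

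(G3) Note that $P\neq\emptyset$ since $t>0$. Let $H=\aff(C)+\lin(P)$. Sliding $\bar u$ along its ray leaves $S_x$ unchanged and moves $k$ along the line $d+\R v$. So we may assume, for all $C$ and $P$ with $u\notin P$, that $k\in H$ only if $H$ contains this line. If $u\in P$ and $k\in H$, then $H$ contains $c+\R u$. In either case $H$ contains $a+\R w$, where $(a,w)$ is $(c,u)$ or $(d,v)$.

We are done if $a\in C$ and $w\in P$, so assume otherwise. If $|C|=2$, then $a\in H\cap\Pi_x=\aff(C)$, and so $a\in C$ by (G2). Hence $P=\{p\}$ with $p\ne w$, and the direction of $C$ lies in $\lin(p,w)$. If $C=\{a'\}$, then $w\in\lin(P)$, and so $w\in P$ by (G1). Hence $0\ne a'-a\in\lin(P)$, which forces $|P|=2$.

In both cases (G2) shows that $P\cup\{w\}$ is an edge with dual edge $C\cup\{a\}$. This edge is incident with $w$ and borders the region of $a$. If it is the leg, then $C\cup P$ consists of three of the points $c,d,v,u$, and the claim holds.

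The only other possibility is that $a=d$, $w=v=v_i$, and the edge is $vp$ with $p=v_{i-1}$. The region $R_{i-1}$ of $d$ lies on its left. So its dual edge is $dd'$, where $d'-d$ is a positive multiple of $\bar p-\bar v$. The slice of $\conv(C)+\cone(P)$ at height $t$ is
\[
[d,d']+t\bar p\qquad\text{or}\qquad d'+t[\bar v,\bar p].
\]
Neither contains $d+t\bar v$, so this possibility does not occur.
\end{proof}

From now on $T_0$, the frames and the potentials are fixed.

\section{Replacing the sites by clusters}\label{sec:clusters}

\noindent
We replace every site by a copy of its cluster of size $\eps$. Each edge of a web then spans an almost flat tetrahedron together with its dual edge. We tune the thickness of these tetrahedra and show that they fit into a triangulation. Constants in terms $O(\eps^j)$ may depend on all the data chosen before $\eps$.

\subsection{Slivers}

For $c\in S_x$ put $c^\eps=\eps c+\eps^2 b_c\in\Pi_x$ in the frame at $x$. For a tip $u$ put $u^\eps=u+\eps b_u$. The \emph{corrections} $b_c\in\R^2$ and $b_u\in\R^3$ are chosen below. For every other vertex $p$ of $T_0$ which is not a site put $p^\eps=p$.

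Let $A_\eps$ be the set of all these points. It has $O(mr)$ elements. As $\eps\to0$ each of them tends to a vertex of $T_0$, its \emph{limit}. For small $\eps$ the polygons $C_v^\eps$ spanned by the points $c^\eps$ subdivide the triangle $N^\eps=c_1^\eps c_2^\eps c_3^\eps$.

If a site $y$ is a vertex of the web at $x$, then $x$ is the $i$-th in-neighbor of $y$ for some $i$. When working with this web we write $y^\eps$ for the point $c_i^\eps$ of the cluster at $y$.

\begin{dfn}[Sliver]
Let $e=vw$ be an edge of the web at $x$, with dual edge $cd$. Its \emph{sliver} is the tetrahedron $[c^\eps,d^\eps,w^\eps,v^\eps]$. The \emph{thickness} of the sliver is
\[
\gamma_e=\varphi_{c^\eps d^\eps}(w^\eps)-\varphi_{c^\eps d^\eps}(v^\eps).
\]
The \emph{inputs} of $x$ are the six segments $c_i^\eps u_i^\eps$ and $c_i^\eps v_{i+1}$.
\end{dfn}

Every port is a triangle of a web. Hence:
\begin{equation}\label{eq:feed}
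\text{each input of a site is an edge of a sliver of one of its in-neighbors.}
\end{equation}

\begin{lem}\label{lem:tune}
For every $\eta>0$ the corrections can be chosen so that $\gamma_e=\eta\eps^2+O(\eps^3)$ for all edges of all webs.
\end{lem}

\begin{proof}
The coefficient of $\eps$ in $\gamma_e$ is $\det(d-c,\bar w-\bar v)$, which is zero by Proposition~\ref{prop:web}(3). The coefficient of $\eps^2$ has the form
\[
g_e=\det(b_d-b_c,\,\bar w-\bar v)+h_e ,
\]
where $h_e$ involves no corrections other than those of tips among $v$ and $w$. We make all $g_e$ equal to $\eta$ in three rounds. Each round is carried out at all sites before the next one begins.

First apply Lemma~\ref{lem:sum} to the polygons $C_v^\eps$ and the points $v^\eps$. The gaps of the sides of $N^\eps$ are zero, and the other gaps are the thicknesses $\gamma_e$ of the bounded edges. Comparing coefficients of $\eps^2$ gives
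\[
\sum_{e\text{ bounded}}g_e=h-\sum_{i=1}^3\det(b_{c_i}-b_{c_{i-1}},\,\bar v_i),
\]
where $h$ is independent of all corrections. Choose $b_{c_1},b_{c_2},b_{c_3}$ so that this equals $33\eta$.

Second, for the leg $e=v_iu_i$ the number $g_e$ is a nonconstant affine function of $b_{u_i}$. Choose $b_{u_i}$ so that $g_e=\eta$.

Third, the corrections belonging to the triangles of the web change the vector $(g_e)_{e\text{ bounded}}$ by a linear map. A vector $(\lambda_e)$ is orthogonal to the image of this map if and only if $\sum\lambda_{vw}(\bar w-\bar v)=0$ around each triangle. This says that $\lambda$ is constant on the edges of each triangle, and hence constant. So the image consists of all vectors with sum zero, and we can make every $g_e$ equal to $\eta$.
\end{proof}

We now specify $\eta$. Let $yw$ be an edge of the web at $x$, with dual edge $cd$, where $y$ is a site. For distinct $a,a'\in S_y$ we have
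\begin{equation}\label{eq:kappa}
\varphi_{c^\eps d^\eps}(a^\eps)-\varphi_{c^\eps d^\eps}\bigl((a')^\eps\bigr)=\kappa\eps^2+O(\eps^3).
\end{equation}
Here $\kappa=\det(d-c,\xi)$, where $\xi$ is the derivative at $y$ of the map $p\mapsto\bar p$ of the frame at $x$, applied to the vector $a-a'$. So $\kappa$ does not depend on the corrections. It vanishes only if $a-a'$ is parallel to the plane through $x,y,w$. Condition (G2) at $y$ excludes this, since $x$ is not a vertex of the web at $y$. Fix $\eta>0$ such that $40\eta<|\kappa|$ in all these cases, and fix the corrections by Lemma~\ref{lem:tune}.

Finally let $\eps>0$ be sufficiently small. Let $A$ be obtained by moving the interior points of $A_\eps$ into general position, by an amount which is sufficiently small in terms of $\eps$. We use the same names for corresponding points of $A_\eps$ and $A$. Nondegenerate tetrahedra of $A_\eps$ have the same orientation in $A$.

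\subsection{Triangulations containing the slivers}

A ring is \emph{locked} in a triangulation of $A$ if the triangulation contains all slivers of all its sites.

\begin{prop}\label{prop:exist}
For every set $I$ of rings there is a triangulation of $A$ in which exactly the rings in $I$ are locked.
\end{prop}

\begin{proof}
We modify the sum of the positive tetrahedra of $T_0$. Replace each tip $u$ by $u^\eps$. Replace each site outside the rings in $I$ by one fixed point of its cluster. These rings will not be locked, since their other cluster points stay unused.

Now let $x$ be a site of a ring in $I$. The link of $x$ in $T_0$ is a triangulated sphere containing $G_x$. So every tetrahedron at $x$ lies over one face of $G_x$. In this tetrahedron replace $x$ by the cluster point of that face. Then add the following tetrahedra, where we omit the superscripts $\eps$.
\begin{enumerate}
\item For each edge $pq$ of $G_x$, with the face of $c$ on its left and the face of $d$ on its right, add $[c,d,q,p]$.
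\item Triangulate each polygon $C_v^\eps$ by diagonals. For each counterclockwise triangle $abc$ in $C_v^\eps$ add $[a,b,c,v]$ and $-[a,b,c,s_0]$.
\end{enumerate}

The changes at different sites do not interfere. By Lemma~\ref{lem:extend}, two sites are adjacent in $T_0$ only if they form an arc $x\to y$, say with $x$ the $i$-th in-neighbor. In the link of $y$ the vertex $x$ lies in the interior of the face corresponding to $R_i$. So in every tetrahedron containing $x$ and $y$, the site $y$ is replaced by the point $y^\eps$ used in (1) and~(2).

All tetrahedra are positive for small $\eps$. For the old ones this holds by continuity, and for those in (2) because $z(v)>0>z(s_0)$. The tetrahedra in (1) on edges of the web are the slivers, which are positive by \eqref{eq:vol} and Lemma~\ref{lem:tune}. The other six are positive by \eqref{eq:back}, since $c_{i-1}-c_i$ is a positive multiple of $\delta_i$.

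It remains to compute the boundary. The two copies of an interior triangle of $T_0$ still cancel, unless the triangle is $xpq$ for a site $x$ as above and an edge $pq$ of $G_x$. In that case they leave $[d,p,q]-[c,p,q]$. Adding $\partial[c,d,q,p]$ turns this into $[c,d,p]-[c,d,q]$.

These terms cancel at the vertices $u_i$ and $s_i$ of degree two. At $v\in V$ they add up to minus the cone from $v$ over the counterclockwise boundary of $C_v^\eps$. At $s_0$ they add up to the cone over the counterclockwise boundary of $N^\eps$. The boundary of the tetrahedra in (2) is exactly the negative of this sum. So the total boundary is $\partial\Delta$, and Lemma~\ref{lem:chain} applies.
\end{proof}

\section{Forcing}\label{sec:forcing}

\noindent
The next result is the heart of the paper. It concerns an arbitrary triangulation of $A$, which need not resemble $T_0$ and need not be full.

\begin{thm}\label{thm:force}
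If a triangulation $T$ of $A$ contains the six inputs of a site $x$, then it contains all slivers of $x$.
\end{thm}

\begin{proof}
We work in the frame at $x$. There are finitely many combinatorial possibilities for $T$, so it suffices to prove each of the following claims for sufficiently small $\eps$.

\smallskip
\emph{Step 1: the slivers of the legs are in $T$.}
Use the notation of (G3). The edges $c^\eps u^\eps$ and $d^\eps v$ are inputs, so they are in $T$. After magnification by $1/\eps$ they converge to two rays through $k$. Join them by a segment $\ell$, with endpoints in their relative interiors, which converges to $k$ after magnification.

Let $\sigma$ be a simplex on at most three points of $A$ which meets $\ell$ for arbitrarily small $\eps$. Let $C\subseteq S_x$ describe its vertices in the cluster at $x$, and let $P$ be the set of limits of its other vertices. By (G1) the vectors in $P$ are linearly independent. In particular $x\notin\conv(P)$, and so $C\ne\emptyset$. Moreover, in a point of $\sigma\cap\ell$ the vertices outside the cluster have barycentric coordinates $O(\eps)$. Passing to the limit gives $k\in\conv(C)+\cone(P)$. By (G3), and because $u$ and $v$ are not sites, $\sigma$ contains one of the two inputs.

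A tetrahedron of $T$ which meets $\ell$ has a proper face which meets $\ell$. Hence $\ell$ is covered by the open stars of the two inputs. As $\ell$ is connected, these stars intersect. So a simplex of $T$ contains both inputs, and this simplex is the sliver. In particular, the three sides of $N^\eps$ are edges of $T$.

\smallskip
\emph{Step 2: $T$ induces a triangulation of $N^\eps$ with nonnegative gaps.}
Draw $T$ on the points $A_\eps$. By Lemma~\ref{lem:chain} its nondegenerate tetrahedra tile $\Delta$. No edge of $T$ meets the interior of one of them, since this would persist in $A$. The only points of $A_\eps$ on $\Pi_x$ are those of the cluster. By (G1), no segment between two points outside the cluster meets $N^\eps$.

Let $\sigma$ be a nondegenerate tetrahedron which meets $N^\eps$ in a set of dimension two. Suppose that $\sigma$ has vertices strictly on both sides of $\Pi_x$. An edge joining two such vertices crosses $\Pi_x$ outside $N^\eps$. So the interior of the polygon $\sigma\cap\Pi_x$ meets a side of $N^\eps$, which is impossible. Therefore $\sigma$ has a facet in $\Pi_x$.

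The facets of those $\sigma$ which lie in front tile $N^\eps$. As no three cluster points are collinear, they form a triangulation $\mathcal T$ of $N^\eps$. Assign to each triangle $\tau$ of $\mathcal T$ the fourth vertex $p_\tau$ of its tetrahedron, called its \emph{apex}. Assign $v_i$ to the outside of $c_{i-1}^\eps c_i^\eps$.

The gap of an interior edge is nonnegative, because the two tetrahedra over the adjacent triangles do not overlap. For a side put $\varphi=\varphi_{c_{i-1}^\eps c_i^\eps}$. Near the midpoint of the side, the tetrahedron over the adjacent triangle $\tau$ fills the wedge $\varphi\ge\varphi(p_\tau)$. The sliver of the leg fills the wedge $\varphi(u_i^\eps)\le\varphi\le\varphi(v_i)$, which has nonempty interior. So $\varphi(p_\tau)\ge\varphi(v_i)$. Thus this gap is nonnegative as well, and $p_\tau\ne u_i^\eps$.

Apply Lemma~\ref{lem:sum} both to $\mathcal T$ and to the polygons $C_v^\eps$ with the points $v^\eps$. The boundary terms agree. By Lemma~\ref{lem:tune} the sum of the gaps of $\mathcal T$ is therefore
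\begin{equation}\label{eq:total}
33\eta\eps^2+E+O(\eps^3),\qquad\text{where}\quad
E=\sum_{\tau}\frac{2\area(\tau)}{z(p_\tau)}-\sum_{v\in V}\frac{2\area(C_v^\eps)}{z(v^\eps)} .
\end{equation}

\smallskip
\emph{Step 3: $\mathcal T$ refines the polygons $C_v^\eps$, and the apices over $C_v^\eps$ have the limit $v$.}
Clearly $E=O(\eps^2)$. As the gaps are nonnegative, each of them is $O(\eps^2)$. On the other hand, if the points assigned to the two sides of an edge $a^\eps b^\eps$ have the limits $p$ and $q$, then its gap is
\[
\eps\det(b-a,\,\bar p-\bar q)+O(\eps^2).
\]
So this determinant vanishes. By (G2), either $p=q$, or $\{a,b\}$ is dual to the edge $\{p,q\}$.

Hence the limit of the apex can change only across dual edges. It has a constant value $\pi(v)$ over the interior of each $C_v^\eps$. For each bounded edge $vw$ we have
\[
\pi(v)=\pi(w)\qquad\text{or}\qquad\{\pi(v),\pi(w)\}=\{v,w\}.
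\]
Along the sides of $N^\eps$ we get $\pi(v_i)\in\{v_i,u_i\}$. Step~2 excludes $u_i$, so $\pi(v_i)=v_i$.

Suppose that $\pi(v)=p\ne v$ for some $v\in V$. Then $\pi(w)=p$ for every neighbor $w\in V\setminus\{p\}$ of $v$. The graph of a triangulated triangle stays connected when a vertex is deleted. So $\pi$ equals $p$ on all of $V\setminus\{p\}$, which contradicts $\pi(v_i)=v_i$. Thus $\pi$ is the identity, and the claim follows.

\smallskip
\emph{Step 4: the slivers of the bounded edges are in $T$.}
By Step~3 we have $z(p_\tau)=z(v^\eps)+O(\eps)$ for $\tau\subseteq C_v^\eps$. Hence $E=O(\eps^3)$, and by \eqref{eq:total} every gap is less than $34\eta\eps^2$.

Let $vw$ be a bounded edge, directed so that $w$ is not a site. Let $cd$ be its dual edge, and put $\varphi=\varphi_{c^\eps d^\eps}$. By Step~3, $c^\eps d^\eps$ is an edge of $\mathcal T$. The apex on its left is $w^\eps$, and the apex $p$ on its right has the limit $v$.

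The link of this edge in $T$ is a cycle which winds once around it. Consider the path in this cycle from $w^\eps$ to $p$ which runs in front, between the two tetrahedra over $\mathcal T$. Each vertex $q$ of the path lies in the closed wedge between $w^\eps$ and $p$. This is clear in $A$, and it holds in $A_\eps$ because the last perturbation is sufficiently small. Hence
\[
|\varphi(q)-\varphi(w^\eps)|<34\eta\eps^2 .
\]
As in Step~3, (G2) shows that the limit of $q$ is $v$ or $w$. If the limit is not a site, then $q$ is $v^\eps$ or $w^\eps$. Otherwise $v$ is a site and $q$ is in its cluster. Then $|\varphi(q)-\varphi(v^\eps)|<36\eta\eps^2$ by Lemma~\ref{lem:tune}. By \eqref{eq:kappa} and the choice of $\eta$ this forces $q=v^\eps$.

So the path is the single edge $w^\eps v^\eps$, and the sliver of $vw$ is in $T$.
\end{proof}

\section{Local moves}\label{sec:main}

\noindent
We now follow the implications around each ring and collect the consequences.

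\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. For all integers $m\ge6$, $r\ge1$ and $n\ge Cmr$ there is a set $A$ of $n$ points in general position in $\R^3$, together with a map $\Lambda$ from its triangulations to the subsets of $\{1,\dots,r\}$, such that:
\begin{enumerate}
\item if $\Lambda(T)\not\subseteq\Lambda(T')$, then $T\setminus T'$ contains $\lfloor m/2\rfloor$ pairwise disjoint tetrahedra;
\item every subset is the value of $\Lambda$ on some full triangulation;
\item $\Lambda(T)=\emptyset$ for every regular triangulation $T$.
\end{enumerate}
\end{thm}

\begin{proof}
Take the set $A$ of Section~\ref{sec:clusters}. By the remark after Lemma~\ref{lem:extend} we may assume that it has exactly $n$ points. Let $\Lambda(T)$ be the set of rings locked in $T$.

Suppose a triangulation contains all slivers of one layer of a ring. By \eqref{eq:feed} it contains all inputs of the next layer. By Theorem~\ref{thm:force} it then contains all slivers of that layer. Going around, we see that the ring is locked.

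So if a ring is locked in $T$ but not in $T'$, then each of its $m$ layers has a sliver in $T\setminus T'$. The slivers of layer $j$ use only cluster points and satellites of the layers $j$ and $j+1$. Taking every second layer gives $\lfloor m/2\rfloor$ tetrahedra of $T$ with no common vertices. This proves~(1).

In particular $\Lambda$ is invariant under $2$-moves, and so under flips. For (2), start from Proposition~\ref{prop:exist} and insert the unused points one at a time. Each insertion is a flip. For (3), recall that any two regular triangulations are connected by flips, since they are vertices of the secondary polytope, whose edges are flips \cite[Ch.~7]{GKZ}. The triangulation consisting of $\Delta$ alone is regular and has no locked ring.
\end{proof}

Taking $r=1$ and $m=\lfloor n/C\rfloor$ gives the two classes described in the introduction. The Delaunay triangulation is regular, so we obtain a negative answer to Shewchuk's question.

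\begin{cor}\label{cor:delaunay}
There is a constant $c>0$ such that, for all large $n$, some set of $n$ points in general position in $\R^3$ has a full triangulation $T$ with the following property. In every sequence of triangulations which leads from $T$ to a regular triangulation, some step removes at least $cn$ pairwise disjoint tetrahedra.
\end{cor}

This is optimal up to the constant, as a triangulation has at most $n/4$ pairwise disjoint tetrahedra.

\begin{cor}
There is a constant $c>0$ such that for $1\le k\le cn$ some set of $n$ points in general position in $\R^3$ has $2^{\lfloor cn/k\rfloor}$ full triangulations, no two of which are connected by a sequence of $k$-moves.
\end{cor}

\begin{proof}
Take $c=1/(6C)$, $m=2k+4$ and $r=\lfloor cn/k\rfloor$. Since $\lfloor m/2\rfloor>k$, part (1) of the theorem shows that $\Lambda$ is invariant under $k$-moves.
\end{proof}

In the plane flips connect all triangulations. In every other dimension $d\ge3$ there is a linear gap.

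\begin{cor}
Let $d\ge3$. For all large $n$ there is a set of $n$ points in general position in $\R^d$ whose triangulations split into two classes, both containing full triangulations, such that triangulations from different classes differ in $\Omega(n)$ maximal simplices.
\end{cor}

\begin{proof}
We use one-point suspensions; see \cite{DRS}. Take the set $A$ of Corollary~\ref{cor:delaunay} with $n-d+3$ points, and choose interior points $p_1,\dots,p_{d-3}\in A$. In $\R^3\times\R^{d-3}$ replace $p_i$ by the two points $p_i^\pm=(p_i,\pm e_i)$. The convex hull is an iterated bipyramid over $\Delta$. It is simplicial, and all other points are interior.

A full triangulation of $A$ lifts, one suspension at a time, to a full triangulation of the new set. In a maximal simplex containing $p_i$ we replace $p_i$ by both $p_i^+$ and $p_i^-$, and every other maximal simplex is joined to each of these two points. The lifts survive a small perturbation into general position.

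The simplex $F=\{p_1^+,\dots,p_{d-3}^+\}$ is a face of the convex hull, and so it is a face of every triangulation. Its link is a triangulation of the contraction by $F$. This contraction has the oriented matroid of $A$, with $p_i^-$ in the role of $p_i$. So the link is a triangulation of $A$, and for the lift of $T$ it is $T$. Divide the triangulations according to whether this link is locked, and apply Theorem~\ref{thm:main}(1).
\end{proof}

\section{Concluding remarks and open problems}\label{sec:final}

\noindent
Our constants are large, and we have not tried to estimate them. The triangulations of Proposition~\ref{prop:exist} have $O(n)$ tetrahedra, whereas a triangulation of $n$ points in $\R^3$ can have quadratically many. If one counts all changed tetrahedra instead of disjoint ones, can the gap between two classes be quadratic?

Lemma~\ref{lem:extend} makes essential use of interior points. So our results say nothing about the vertex sets of convex $3$-polytopes, and we do not know whether moves of bounded size connect their triangulations. The same question can be asked for the Cayley embedding of two polygons, that is, for the fine mixed subdivisions of their Minkowski sum. We also make no claim that a locked triangulation is isolated, since the tetrahedra between the slivers may admit flips.

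Finally, the proof of Theorem~\ref{thm:force} relies on general position, and products of simplices are very far from that. By \cite{Liu} flips do not connect the fine mixed subdivisions of $n\Delta_4$ for large $n$. It would be interesting to know whether, for fixed $d$, the fine mixed subdivisions of $n\Delta_{d-1}$ are connected by moves which involve only a bounded number of the $n$ summands.

\end{document}
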